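\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ebb}{\mathbb E}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathfrak m}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\sqf}{\sideset{}{^\flat}\sum}

\begin{document}

\title[The Marcinkiewicz--Salem conjecture]
{The Marcinkiewicz--Salem conjecture on Riemann sums and its critical exponent}
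\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Riemann sums $R_nf(x)=\frac1n\sum_{k<n}f(x+k/n)$ are the conditional
expectations attached to the Khinchin action $x\mapsto nx$ on the circle.
Marcinkiewicz and Salem conjectured in 1940 that their arithmetic means converge
almost everywhere for every $f\in L^2(\T)$. We prove this conjecture and find the
critical exponent. Let $p_0=1.4214\ldots$ be the root in $(1,2)$ of
$p^p(p-1)^{2-p}=1$. The means converge almost everywhere for all $f\in L^p(\T)$
when $p>p_0$, and they are almost everywhere unbounded for some function lying in
every $L^p(\T)$ with $p<p_0$. The maximal inequality behind the positive result
holds uniformly for all commuting families of conditional expectations indexed by
the primes. The negative result comes from the homomorphism $n\mapsto\log n$,
which also obstructs Khinchin's conjecture.
\end{abstract}

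\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\T=\R/\Z$ carry Lebesgue measure $\m$, and put $T_nf(x)=f(nx)$ for $n\ge1$.
Following Fan, Fan and Li \cite{FFL}, we call this action of the multiplicative
semigroup of positive integers the \emph{Khinchin action}. Two classical
conjectures concern its arithmetic means.

The first is due to Khinchin \cite{Kh}, who expected
$\frac1N\sum_{n\le N}T_nf$ to converge almost everywhere to $\int f\,d\m$ for
indicators of measurable sets. Marstrand \cite{Ma} showed that it does not.
In \cite{FFL}, the analogous property of a sequence $(\lambda_n)$ is tested on
other actions of the semigroup by a transference principle. It is deduced that the
property fails whenever $(\lambda_n)$ is strictly increasing and
$\liminf\log\log\lambda_n/\log n=0$. As in Quas--Wierdl \cite{QW}, the
obstruction is the homomorphism $n\mapsto\log n$.

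The second conjecture concerns the orthogonal projections onto the ranges of the
$T_n$. These are the \emph{Riemann sums}
\[
 R_nf(x):=T_nT_n^*f(x)=\frac1n\sum_{k=0}^{n-1}f\Big(x+\frac kn\Big).
\]
Jessen \cite{Je} proved that $R_{n_k}f\to\int f\,d\m$ almost everywhere for
$f\in L^1(\T)$ if $n_k\uparrow\infty$ and $n_k\mid n_{k+1}$. Rudin \cite{Ru}
found a bounded function for which the full sequence $(R_nf)$ diverges almost
everywhere. Bourgain \cite{B88} later derived the examples of Rudin and Marstrand
from a single entropy criterion. Marcinkiewicz and Salem \cite{MS} studied the means
\begin{equation}\label{eq:means}
 \frac1N\sum_{n=1}^NR_nf(x).
\end{equation}
They obtained almost everywhere convergence under a regularity condition which
amounts to $\sum_{|k|\ge3}|\hat f(k)|^2\log\log|k|<\infty$, and they conjectured
that $f\in L^2(\T)$ is enough. The closest earlier result is Bourgain's theorem
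\cite{B90} that the logarithmic means $\frac1{\log N}\sum_{n\le N}\frac1nR_nf$
converge almost everywhere for $f\in L^2(\T)$. The history of the conjecture is
surveyed in \cite{RW} and \cite[Chapter 11]{We}. We know of no earlier proof of it,
even for bounded functions.

We prove the conjecture and determine how far it extends below $L^2$.
For $1<p\le2$, let $p'=p/(p-1)$ and
\begin{equation}\label{eq:cp}
 \kappa(p):=p^{-1/p}(p')^{-1/p'},\qquad c(p):=\kappa(p)^2 .
\end{equation}
As $p$ goes from $1$ to $2$, $c(p)$ decreases from $1$ to $1/4$, while $1/p'$
increases from $0$ to $1/2$. Let $p_0$ be the point where $c(p)=1/p'$. Equivalently,
\[
 p_0^{\,p_0}(p_0-1)^{2-p_0}=1,\qquad p_0=1.4214\ldots
\]
The maximal operator of \eqref{eq:means} is
$R^*f:=\sup_{N\ge1}\frac1N\sum_{n\le N}R_n|f|$.

\begin{theorem}\label{thm:conv}
Let $p>p_0$. Then $R^*$ is bounded on $L^p(\T)$, and for every $f\in L^p(\T)$,
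\[
 \lim_{N\to\infty}\frac1N\sum_{n=1}^N\Big|R_nf(x)-\int_\T f\,d\m\Big|=0
 \qquad\text{for $\m$-a.e. }x.
\]
In particular, the Marcinkiewicz--Salem conjecture is true.
\end{theorem}

Thus, for almost every $x$, the Riemann sums of such a function tend to its integral
along a set of integers of density one. By Rudin's example, the exceptional integers
cannot be dispensed with. The exponent $p_0$ is sharp.

\begin{theorem}\label{thm:div}
The operator $R^*$ is unbounded on $L^{p_0}(\T)$. Moreover, there is a function
$f\ge0$, belonging to $L^p(\T)$ for all $p<p_0$, such that
\[
 \limsup_{N\to\infty}\frac1N\sum_{n=1}^NR_nf(x)=\infty
 \qquad\text{for $\m$-a.e. }x.
\]
\end{theorem}

We do not decide whether \eqref{eq:means} converges almost everywhere for every
$f\in L^{p_0}(\T)$.

Theorem \ref{thm:conv} will follow from an inequality in which the circle plays no
role. In the spirit of \cite[Theorem 1.1]{FFL}, it is uniform over all models.

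\begin{theorem}\label{thm:abstract}
For each $p>p_0$ there is a constant $C_p$ with the following property. Let
$(E_\ell)$ be commuting conditional expectations on a probability space $X$, indexed
by the primes $\ell$. For squarefree $n$ put $E_n=\prod_{\ell\mid n}E_\ell$. Then
\[
 \Big\|\sup_{N\ge1}\frac1N\sum_{\substack{n\le N\\ n\ \mathrm{squarefree}}}E_n|f|\Big\|_p
 \le C_p\|f\|_p\qquad(f\in L^p(X)).
\]
\end{theorem}

The same exponent governs averages over Farey fractions. Let $\cF_N$ be the set of
rationals in $[0,1)$ with denominator at most $N$.

\begin{corollary}\label{cor:farey}
If $f\in L^p(\T)$ with $p>p_0$, then
$\frac1{\#\cF_N}\sum_{r\in\cF_N}f(x+r)\to\int f\,d\m$ almost everywhere. For the
function of Theorem \ref{thm:div}, these averages are almost everywhere unbounded.
\end{corollary}

Let us indicate where $p_0$ comes from. For the Khinchin averages, the homomorphism
$\log$ turns the action into translations of the line, so that a point can record the
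size of the integer applied to it. A projection $R_\ell$ can only resample one
coordinate of the point. We show that, in $L^p$, resampling records the
translation by $\log\ell$ with efficiency at most $c(p)$ (Lemma \ref{lem:shift}),
and that this efficiency is attained. The primes with $\log\ell\le K$ then produce a
factor $K^{c(p)}$. It competes with a factor $K^{1/p'}$, the price of spreading over
$K$ values of $\log n$.

Several ingredients are borrowed. Realizing a product of Markov operators as an
average of martingales goes back to Rota \cite{Ro}. Decomposing the kernel by
frequency and interpolating with an $L^2$ estimate is the scheme familiar from
the spherical maximal theorem \cite{St76}. The bound for Euler products in
Lemma \ref{lem:euler} is of the kind used to prove Lipschitz estimates for means of
multiplicative functions; see Granville--Soundararajan \cite{GS}. The counterexample
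lives on a product over primes, as Rudin's does, and uses the homomorphism of
\cite{QW,FFL}. It is completed by random translations, as in
\cite{St61} and \cite[Section 4]{FFL}.

\medskip
\emph{Notation and conventions.} The letter $\ell$ always denotes a prime,
$\omega(n)$ is the number of prime factors of $n$, and $\sum^\flat$ is a sum over
squarefree integers. Constants $C$ may depend on $p$ and on parameters fixed along the
way, but never on $X$, on $(E_\ell)$, or on the indices $j,J,m$. For integers
$0\le j\le J$, let
\[
 \cP_{j,J}:=\{\ell:\ 2^j<\log\ell\le2^J\}.
\]
We write $\cN_{j,J}$ for the set of squarefree integers (including $1$) composed of
primes from $\cP_{j,J}$, and $\cN_j$ for the set of those composed of primes with
$\log\ell\le2^j$. In Sections \ref{sec:model}--\ref{sec:global}, $X$ and $(E_\ell)$
are as in Theorem \ref{thm:abstract}.

Section \ref{sec:model} collects the preliminaries. Section \ref{sec:L2} treats
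$p=2$, which is all that the conjecture requires. Sections \ref{sec:local} and
\ref{sec:global} reach the full range $p>p_0$, and Section \ref{sec:obstruction}
contains the counterexample.

\section{Primes and a random martingale}\label{sec:model}

\subsection{Sums over primes}
The prime number theorem with its classical error term \cite[Theorem 6.9]{MV} gives,
for some constant $C_0$,
\begin{equation}\label{eq:mertens}
 \sum_{\log\ell\le u}\frac1\ell=\log u+C_0+O(u^{-2})\qquad(u\ge1).
\end{equation}
Consequently, for $1\le u\le v$ and $w\ge1$,
\begin{equation}\label{eq:primes}
 \sum_{u\le\log\ell\le u+w}\frac1\ell\le C\frac wu,\qquad
 \prod_{u<\log\ell\le v}\Big(1+\frac1\ell\Big)\asymp\frac vu,\qquad
 \sum_{\log\ell\le u}\frac{\log\ell}\ell\le Cu .
\end{equation}
Also $\sum_{\ell\in\cP_{j,j+m}}1/\ell\le m\log2+C$.

\subsection{The random martingale}
Select each prime $\ell$ independently with probability $1/(\ell+1)$. The symbols
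$\Pbb$ and $\Ebb$ refer to this selection. Let $a_j$ be the product of the selected
primes with $\log\ell\le2^j$. Then
\begin{equation}\label{eq:law}
 \Pbb(a_j=a)=\frac1{z_ja}\quad(a\in\cN_j),\qquad
 z_j:=\prod_{\log\ell\le2^j}\Big(1+\frac1\ell\Big)\asymp2^j .
\end{equation}
For a function $f$ on $X$, put $f_j:=E_{a_j}f$ and $f^*:=\sup_{j\ge0}E_{a_j}|f|$.

\begin{lemma}\label{lem:model}
Let $1<p\le2$, $f\in L^p(X)$ and $m\ge1$.
\begin{enumerate}
\item[\textup{(i)}] For every outcome of the selection, $\|f^*\|_p\le p'\|f\|_p$.
\item[\textup{(ii)}] $\displaystyle
 \Ebb\sum_{j\ge0}\ \sum_{\ell\in\cP_{j,j+m}}\frac1\ell
 \big(\|f_j\|_p^p-\|E_\ell f_j\|_p^p\big)\le Cm^2\|f\|_p^p$.
\item[\textup{(iii)}] $\Pbb(\log a_j>2^jt)\le Ce^{-t}$ for all $j\ge0$ and $t\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $a_j\mid a_{j+1}$, the sequence $(E_{a_j}|f|)$ is a reverse martingale, and (i) is
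Doob's inequality.

For (ii), fix $j<i\le j+m$. For $\ell\in\cP_{i-1,i}$, consider the event that $\ell$ is
the only selected prime of $\cP_{i-1,i}$. These events are disjoint and independent of
$a_j$, and they have probability at least $1/(C\ell)$. On such an event
$\|f_{j+m}\|_p\le\|E_\ell f_j\|_p$, while $\|f_{j+m}\|_p\le\|f_j\|_p$ always. Hence
\[
 \Ebb\sum_{\ell\in\cP_{i-1,i}}\frac1\ell\big(\|f_j\|_p^p-\|E_\ell f_j\|_p^p\big)
 \le C\,\Ebb\big(\|f_j\|_p^p-\|f_{j+m}\|_p^p\big).
\]
There are $m$ values of $i$, and the sum over $j$ of the right side telescopes to at most
$Cm\|f\|_p^p$.

Finally, \eqref{eq:primes} gives
\[
 \Ebb\,a_j^{2^{-j}}=\prod_{\log\ell\le2^j}\Big(1+\frac{\ell^{2^{-j}}-1}{\ell+1}\Big)
 \le\exp\Big(C2^{-j}\sum_{\log\ell\le2^j}\frac{\log\ell}\ell\Big)\le C,
\]
and (iii) follows from Markov's inequality.
\end{proof}

\section{Frequency decomposition and the $L^2$ estimate}\label{sec:L2}

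\subsection{The decomposition}
For $f\ge0$ let
\[
 \cS f:=\sup_{u\ge0}\ \sqf_{u-1<\log n\le u}\frac1nE_nf .
\]
Cutting $[1,N]$ at the points $Ne^{-k}$, we get, for every real $N\ge1$,
\begin{equation}\label{eq:toS}
 \frac1N\sqf_{n\le N}E_nf\le\sum_{k\ge0}e^{-k}\cS f\le2\cS f .
\end{equation}

Fix a Schwartz function $\varphi\ge0$ such that $\varphi\ge1$ on $[-2,2]$ and
$\hat\varphi(\tau)=\int\varphi(u)e^{-i\tau u}du$ is supported in $[-1,1]$. Fix also a
smooth function $\chi$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $j\ge0$ define
$\varphi_j$ and $\psi_j$ by
\[
 \hat\varphi_j(\tau)=\hat\varphi(\tau)\chi(2^j\tau),\qquad\psi_j=\varphi_j-\varphi_{j+1}.
\]
Then $\varphi_0=\varphi$, the support of $\hat\psi_j$ lies in
$\{2^{-j-1}\le|\tau|\le2^{1-j}\}$, and
\begin{equation}\label{eq:kernel}
 |\hat\psi_j|+2^{-j}|\hat\psi_j'|\le C,\qquad
 |\varphi_j(u)|+|\psi_j(u)|\le C2^{-j}(1+2^{-j}|u|)^{-2}.
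\end{equation}
For $m\ge1$ put
\[
 \cG_mf:=\sup_{j\ge0}\ \sup_{2^{j+m-1}\le u\le2^{j+m}}
 \Big|\sum_{n\in\cN_{j+m}}\frac1n\,\psi_j(u-\log n)E_nf\Big| .
\]

Suppose that $2^{J-1}\le u\le2^J$ with $J\ge1$. The integers occurring in $\cS f$ at $u$
belong to $\cN_J$, and their contribution is at most
$\sum_{n\in\cN_J}n^{-1}\varphi(u-\log n)E_nf$. Write
$\varphi=\varphi_J+\sum_{j<J}\psi_j$. By \eqref{eq:law} and \eqref{eq:kernel}, the term
$\varphi_J$ contributes at most $C\,\Ebb f_J$. When $u\le1$, only $n=1,2$ occur. Therefore
\begin{equation}\label{eq:decomp}
 \cS f\le f+E_2f+C\,\Ebb f^*+\sum_{m\ge1}\cG_mf .
\end{equation}
By Lemma \ref{lem:model}(i) and Minkowski's inequality, it remains to bound the
operators $\cG_m$. Throughout, we set
\[
 \gamma:=\frac12-\frac1\pi>0 .
\]

\begin{proposition}\label{prop:L2}
For all $m\ge1$ and $f\in L^2(X)$, we have $\|\cG_mf\|_2\le Cm^22^{-\gamma m}\|f\|_2$.
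\end{proposition}

\subsection{Euler products}
Fix $j\ge0$ and $m\ge1$, and write $J=j+m$ and $\cP=\cP_{j,J}$. For $S\subset\cP$ put
\[
 W_S(\tau):=\prod_{\ell\in S}(1+\ell^{-1-i\tau}),\qquad
 d_S:=\sum_{\ell\in\cP\setminus S}\frac1\ell\le Cm .
\]

\begin{lemma}\label{lem:euler}
For every $S\subset\cP$,
\begin{align*}
 2^{-j}\int\big|(\hat\psi_jW_\cP)'\big|^2d\tau&\le Cm\,4^{(1-\gamma)m},\\
 2^{-j}\int\big|\big(\hat\psi_j(W_S-W_\cP)\big)'\big|^2d\tau&\le Cm^2\,4^{(1-\gamma)m}d_S .
\end{align*}
\end{lemma}

\begin{proof}
Let $\tau$ lie in the support of $\hat\psi_j$, and write $\cos^+=\max(\cos,0)$, a function
of mean $1/\pi$. Since $|\tau|\le2$ and $|\tau|\asymp2^{-j}$, partial summation with
\eqref{eq:mertens} gives
\[
 \log|W_S(\tau)|\le\sum_{\ell\in\cP}\frac{\cos^+(\tau\log\ell)}\ell+C
 \le\int_{2^j}^{2^J}\cos^+(\tau u)\frac{du}u+C\le\frac{m\log2}\pi+C .
\]
This holds for all subsets of $\cP$. Adding the primes of $\cP\setminus S$ to $S$ one at a
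time, we obtain
\begin{equation}\label{eq:W}
 |W_S(\tau)|\le C2^{m/\pi},\qquad|W_S(\tau)-W_\cP(\tau)|\le C2^{m/\pi}d_S .
\end{equation}

Next, $W_S'=-iW_SD_S$, where
\[
 D_S(\tau)=\sum_{\ell\in S}\frac{\log\ell}{\ell^{1+i\tau}+1}
 =\sum_{\ell\in S}\frac{\log\ell}{\ell^{1+i\tau}}+O\Big(\sum_{\ell\in S}\frac{\log\ell}{\ell^2}\Big).
\]
The square of the error term is $O(\sum_{\ell\in S}1/\ell)$. For the main term, majorize
$\one_{[-2,2]}$ by $\varphi$ and expand the square. With \eqref{eq:primes}, this yields
\begin{equation}\label{eq:D}
 \int_{-2}^2|D_S|^2d\tau\le
 C\sum_{\substack{\ell,\ell'\in S\\|\log\ell-\log\ell'|\le1}}\frac{\log\ell\,\log\ell'}{\ell\ell'}
 +C\sum_{\ell\in S}\frac1\ell\le C2^J\sum_{\ell\in S}\frac1\ell .
\end{equation}
Since $2^m4^{m/\pi}=4^{(1-\gamma)m}$, the first assertion follows from \eqref{eq:kernel},
\eqref{eq:W} and \eqref{eq:D}. The second follows in the same way from the identity
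\[
 (W_\cP-W_S)'=-i\big((W_\cP-W_S)D_\cP+W_SD_{\cP\setminus S}\big)
\]
and the bound $d_S^2\le Cmd_S$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:L2}: Decay in $L^2$}

\begin{proof}[Proof of Proposition \ref{prop:L2}]
\emph{Step 1. The large primes.} With $j$, $J=j+m$ and $\cP$ as above, put
\[
 \cK_jh:=2^j\sup_{u\ge2^{J-2}}\Big|\sum_{b\in\cN_{j,J}}\frac1b\,\psi_j(u-\log b)E_bh\Big|
 \qquad(h\in L^2(X)).
\]
The $E_\ell$ are commuting orthogonal projections. So there is an orthogonal
decomposition $h=\sum_{S\subset\cP}h_S$ with $E_\ell h_S=h_S$ for $\ell\in S$ and
$E_\ell h_S=0$ for $\ell\in\cP\setminus S$. The sum over $b$ equals
\[
 \frac1{2\pi}\int e^{i\tau u}\,\hat\psi_j(\tau)
 \Big(W_\cP(\tau)h+\sum_S(W_S-W_\cP)(\tau)h_S\Big)d\tau .
\]
Integrate by parts, and apply the Cauchy--Schwarz inequality on the support of
$\hat\psi_j$, whose length is $O(2^{-j})$. The first part of Lemma \ref{lem:euler} gives
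\begin{equation}\label{eq:K}
 \cK_jh\le Cm2^{-\gamma m}|h|+CH_j(h),
\end{equation}
where
\[
 H_j(h)^2:=4^{-m}2^{-j}\int\Big|\sum_S\big(\hat\psi_j(W_S-W_\cP)\big)'(\tau)\,h_S\Big|^2d\tau .
\]
By orthogonality and the second part of the lemma,
\begin{equation}\label{eq:H}
 \|H_j(h)\|_2^2\le Cm^24^{-\gamma m}\sum_Sd_S\|h_S\|_2^2
 =Cm^24^{-\gamma m}\sum_{\ell\in\cP}\frac1\ell\big(\|h\|_2^2-\|E_\ell h\|_2^2\big).
\end{equation}

\emph{Step 2. The small primes.} Factor $n\in\cN_J$ as $ab$ with $a\in\cN_j$ and
$b\in\cN_{j,J}$. By \eqref{eq:law}, the sum in the definition of $\cG_mf$ is
\[
 z_j\,\Ebb\sum_{b\in\cN_{j,J}}\frac1b\,\psi_j(u-\log a_j-\log b)E_bf_j .
\]
Let $B_j$ be the event $\log a_j>2^{J-2}$. Outside $B_j$ we have $u-\log a_j\ge2^{J-2}$, so
this part of the expectation contributes at most $C\,\Ebb\,\cK_jf_j$. On $B_j$ we use
$z_j|\psi_j|\le C$, together with
\[
 \sum_{b\in\cN_{j,J}}\frac1bE_b|f_j|\le C2^m\,\Ebb\big(E_{a_J}|f|\ \big|\ a_j\big).
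\]
By Lemma \ref{lem:model}(iii), this part contributes at most
\[
 C2^m\,\Ebb(\one_{B_j}f^*)\le C2^m\exp(-2^{m-3})\big(\Ebb (f^*)^2\big)^{1/2}.
\]
Taking the supremum over $j$ and using \eqref{eq:K}, we arrive at
\[
 \cG_mf\le Cm2^{-\gamma m}\big(\Ebb(f^*)^2\big)^{1/2}
 +C\Big(\Ebb\sum_{j\ge0}H_j(f_j)^2\Big)^{1/2}.
\]
The proposition now follows from \eqref{eq:H} and Lemma \ref{lem:model}(i), (ii).
\end{proof}

In view of \eqref{eq:toS} and \eqref{eq:decomp}, this proves Theorem \ref{thm:abstract} for $p=2$.

\section{The $L^p$ estimate for a limited range of primes}\label{sec:local}

Let $1<p\le2$. In this section we keep track of $\log n$ in an extra variable. For
functions on $X\times\R$, define the commuting positive operators
\[
 U_\ell F(x,u):=E_\ell\big[F(\cdot,u-\log\ell)\big](x).
\]
They are contractions of $L^p(X\times\R)$, whose norm we also denote by $\|\cdot\|_p$.

\subsection{The effect of one prime}
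The constant $c(p)$ enters through the following lemma. We shall use the weighted
arithmetic-geometric mean inequality in the form
\begin{equation}\label{eq:amgm}
 a^{1/p}b^{1/p'}\le\kappa(p)(a+b)\qquad(a,b\ge0).
\end{equation}

\begin{lemma}\label{lem:shift}
Let $s=\log\ell$, and let $F\ge0$ belong to $L^p(X\times\R)$. Suppose that
$F(x,u)F(x,u+ks)=0$ for all $(x,u)$ and $k=1,2,3$. Then
\[
 \iint F^{p-1}\,U_\ell F\le c(p)\|F\|_p^p .
\]
\end{lemma}

\begin{proof}
Consider the functions of $(x,u)$
\[
 y_k:=E_\ell\one_{\{F(\cdot,u+ks)>0\}},\qquad v_k:=E_\ell\big[F(\cdot,u+ks)^p\big].
\]
The hypothesis gives $y_{-1}+y_0+y_1+y_2\le1$. The integral to be estimated equals
$\iint E_\ell[F(\cdot,u)]\;E_\ell[F(\cdot,u+s)^{p-1}]$. By the conditional H\"older
inequality, its integrand is at most
\[
 v_0^{1/p}y_0^{1/p'}\cdot v_1^{1/p'}y_1^{1/p}
 =\Big(\frac{v_0y_1}{y_{-1}+y_1}\Big)^{1/p}\Big(\frac{v_1y_0}{y_0+y_2}\Big)^{1/p'}
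 (y_{-1}+y_1)^{1/p}(y_0+y_2)^{1/p'},
\]
with the convention $0/0=0$. Two applications of \eqref{eq:amgm} bound this by
\[
 c(p)\Big(\frac{v_0y_1}{y_{-1}+y_1}+\frac{v_1y_0}{y_0+y_2}\Big).
\]
Replacing $u$ by $u-s$ turns the second fraction into $v_0y_{-1}/(y_{-1}+y_1)$. Hence the
integral is at most $c(p)\iint v_0=c(p)\|F\|_p^p$.
\end{proof}

If $F$ has small support in $u$, the hypothesis of Lemma \ref{lem:shift} nearly holds for
most primes. This gives the next estimate. The trivial bound would have $e^t$ in place
of $e^{c(p)t}$.

\begin{lemma}\label{lem:group}
For every $\varepsilon>0$ there are $t,\eta\in(0,1)$ and $L_0\ge1$ with the following
property. Let $L\ge L_0$, $w\ge1$ and $F\ge0$. Suppose that, for each $x$, the function
$F(x,\cdot)$ vanishes outside a union of at most $\eta L/w$ intervals of length $w$. Then
\[
 \Big\|\prod_{L<\log\ell\le e^tL}\Big(1+\frac{U_\ell}\ell\Big)F\Big\|_p
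 \le e^{(c(p)+\varepsilon)t}\|F\|_p .
\]
\end{lemma}

\begin{proof}
The constants in this proof depend only on $p$. Assume $\|F\|_p=1$, and let $\ell$ run over
the primes in the product. Given $t$, choose $L_0$ by \eqref{eq:mertens} so that
$\sigma:=\sum1/\ell\le t+t^2$. Put $V=\sum U_\ell/\ell$. The product differs from $1+V$ by an
operator of norm at most $e^\sigma-1-\sigma\le Ct^2$. Since
$(a+b)^p\le a^p+pa^{p-1}b+b^p$ for $a,b\ge0$,
\[
 \|F+VF\|_p^p\le1+p\sum_\ell\frac1\ell\iint F^{p-1}U_\ell F+\sigma^p .
\]

Let $F''_\ell$ be the restriction of $F$ to the points $(x,u)$ such that
$F(x,u+k\log\ell)>0$ for some $k\in\{1,2,3\}$. Lemma \ref{lem:shift} applies to
$F-F''_\ell$. Bounding the remaining terms by H\"older's inequality, we get
\[
 \iint F^{p-1}U_\ell F\le c(p)+2\|F''_\ell\|_p^{p-1}.
\]
Fix $(x,u)$, $k$, and one of the intervals carrying $F(x,\cdot)$. By \eqref{eq:primes}, the
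primes for which $u+k\log\ell$ lies in this interval satisfy $\sum1/\ell\le Cw/L$. Hence
$\sum_\ell\ell^{-1}\|F''_\ell\|_p^p\le C\eta$, and so
$\sum_\ell\ell^{-1}\|F''_\ell\|_p^{p-1}\le C\eta^{1/p'}$.

Altogether, the norm in the statement is at most $1+c(p)t+C(t^p+\eta^{1/p'})$. It suffices
to choose first $t$ and then $\eta$ small enough.
\end{proof}

\subsection{A local maximal inequality}
For $h\ge0$ on $X$ and $0\le j<J$, let
\[
 M_{j,J}h:=\sup_{u\in\R}\sum_{\substack{n\in\cN_{j,J}\\u-2^j<\log n\le u}}\frac1nE_nh .
\]

\begin{proposition}\label{prop:local}
If $p_0<p\le2$, then $\|M_{j,J}h\|_p\le C(J-j)\|h\|_p$.
\end{proposition}

\begin{proof}
Since $p>p_0$, we can fix $\varepsilon>0$ with $c(p)+\varepsilon<1/p'$. Let $t,\eta,L_0$ be
given by Lemma \ref{lem:group}. Put $w=2^j$ and
\[
 \|F\|_\star:=\Big\|\sup_{a\in\R}\Big(\frac1w\int_a^{a+w}|F(\cdot,u)|^pdu\Big)^{1/p}\Big\|_{L^p(X)},
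 \qquad\Pi_L:=\prod_{w<\log\ell\le L}\Big(1+\frac{U_\ell}\ell\Big).
\]
By Minkowski's inequality, each $U_\ell$ is a contraction for $\|\cdot\|_\star$. Thus
\begin{equation}\label{eq:trivial}
 \|\Pi_LF\|_\star\le C\frac Lw\|F\|_\star\le C\frac Lw\,w^{-1/p}\|F\|_p\qquad(L\ge w).
\end{equation}

\emph{Step 1. An improvement of \eqref{eq:trivial}.} Let $A(L)$ be the least constant such
that $\|\Pi_LF\|_\star\le A(L)\|F\|_p$ for all $F\ge0$. It is nondecreasing in $L$. We claim that
\begin{equation}\label{eq:A}
 A(L)\le CL^{1/p'}/w\qquad(L\ge w).
\end{equation}
For $L\le L_1:=\max(w,L_0)$ this is contained in \eqref{eq:trivial}.

Let $L\ge L_1$ and $F\ge0$. Call an interval $I=[kw,(k+1)w)$, $k\in\Z$, \emph{heavy} for $x$ if
\[
 \int_IF(x,u)^pdu>\frac w{\eta L}\int_\R F(x,u)^pdu .
\]
Each $x$ has at most $\eta L/w$ heavy intervals. Write $F=F_1+F_2$, where $F_1(x,\cdot)$ is the
restriction of $F(x,\cdot)$ to them. Lemma \ref{lem:group} applies to $F_1$, so
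\[
 \|\Pi_{e^tL}F_1\|_\star\le A(L)\,e^{(c(p)+\varepsilon)t}\|F\|_p .
\]
On the other hand, $\|F_2\|_\star\le(2/(\eta L))^{1/p}\|F\|_p$. Applying the first inequality
of \eqref{eq:trivial} to $F_2$, we obtain
\[
 A(e^tL)\le e^{(c(p)+\varepsilon)t}A(L)+CL^{1/p'}/w .
\]
As $c(p)+\varepsilon<1/p'$, iteration shows that $wA(L)L^{-1/p'}$ is bounded, uniformly in $w$,
along $L=e^{kt}L_1$. Monotonicity of $A$ gives \eqref{eq:A}.

\emph{Step 2. The largest prime factor.} The integer $n=1$ contributes at most $h$ to
$M_{j,J}h$. Fix $j<i\le J$, and let $M^{(i)}h$ be defined like $M_{j,J}h$, using only those $n$
whose largest prime factor is in $\cP_{i-1,i}$. Put
\[
 \Phi(x,u):=\sum_{\ell\in\cP_{i-1,i}}\frac1\ell\,E_\ell h(x)\,\one_{[0,2w)}(u-\log\ell).
\]
If $u-w<\log n\le u$, then $0\le u'-\log n<2w$ for all $u'\in[u,u+w]$. So the sum defining
$M^{(i)}h(x)$ at $u$ is at most $\Pi_{2^i}\Phi(x,u')$ for all these $u'$. Therefore
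$\|M^{(i)}h\|_p\le A(2^i)\|\Phi\|_p$.

For each $u$, the primes occurring in $\Phi(\cdot,u)$ satisfy $\sum1/\ell\le Cw2^{-i}$. By
H\"older's inequality,
\[
 \|\Phi\|_p^p\le(Cw2^{-i})^{p-1}\sum_{\ell\in\cP_{i-1,i}}\frac{2w}\ell\|h\|_p^p,
 \qquad\text{so}\qquad\|\Phi\|_p\le Cw2^{-i/p'}\|h\|_p .
\]
With \eqref{eq:A}, this gives $\|M^{(i)}h\|_p\le C\|h\|_p$. Summing over $i$ completes the proof.
\end{proof}

\section{The maximal inequality above the critical exponent}\label{sec:global}

\subsection{From one range of primes to all ranges}
We now have to take a supremum over $j$. This is possible because $M_{j,j+m}f_j$ can be
much larger than $f_j$ only if the martingale $(f_j)$ loses part of its $L^p$ norm in the
next $m$ steps.

\begin{proposition}\label{prop:global}
Let $p_0<p\le2$ and $0<\delta<1$. There is a constant $C_\delta$ such that
$\|\cG_mf\|_p\le C_\delta m^32^{\delta m}\|f\|_p$ for all $m\ge1$ and $f\in L^p(X)$.
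\end{proposition}

\begin{proof}
By \eqref{eq:kernel}, $|\psi_j|$ is dominated by $2^{-j}$ times a combination, with bounded
total weight, of indicators of intervals of length $2^j$. Factor $n=ab$ with $a\in\cN_j$ and
$b\in\cN_{j,j+m}$, and use \eqref{eq:law}. This gives
\begin{equation}\label{eq:GM}
 |\cG_mf|\le C\,\Ebb\sup_{j\ge0}M_{j,j+m}\big(E_{a_j}|f|\big).
\end{equation}
We may therefore assume $f\ge0$ and estimate $\sup_jM_{j,j+m}f_j$.

\emph{Step 1. Weighted operators.} Fix $j$, and write $M=M_{j,j+m}$ and $\cP=\cP_{j,j+m}$. Let
$\widetilde M$ be defined like $M$, with $1/n$ replaced by $(1+\delta)^{\omega(n)}/n$. For
squarefree $n$ we have $(1+\delta)^{\omega(n)}=\sum_{d\mid n}\delta^{\omega(d)}$. Hence
\[
 \widetilde Mh\le\sum_{d\in\cN_{j,j+m}}\frac{\delta^{\omega(d)}}d\,M(E_dh)\qquad(h\ge0).
\]
By Proposition \ref{prop:local}, the norm of $\widetilde M$ on $L^p(X)$ is at most
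\[
 Cm\prod_{\ell\in\cP}\Big(1+\frac\delta\ell\Big)\le Q:=Cm2^{\delta m}.
\]
In particular, the constant function $\widetilde M1$ is at most $Q$.

For $\ell\in\cP$, let $\widetilde M_\ell$ be the operator $\widetilde M$ of the family obtained by
replacing $E_{\ell'}$ with the identity for all $\ell'\ge\ell$. This is again a commuting family of
conditional expectations, so $\widetilde M_\ell$ also has norm at most $Q$.

\emph{Step 2. The excess.} For $h\ge0$ put $e_\ell(h):=\big(E_\ell h-(1+\delta)h\big)_+$. If
$n=\ell_1\cdots\ell_r$ with $\ell_1<\dots<\ell_r$, induction on $r$ gives
\[
 E_nh\le(1+\delta)^rh+\sum_{i=1}^r(1+\delta)^{r-i}E_{\ell_1\cdots\ell_{i-1}}e_{\ell_i}(h).
\]
Summing over $n$, we obtain
\begin{equation}\label{eq:excess}
 Mh\le Qh+G_j(h),\qquad G_j(h):=\sum_{\ell\in\cP}\frac1\ell\,\widetilde M_\ell\,e_\ell(h).
\end{equation}

By homogeneity and strict convexity,
\[
 \big(b-(1+\delta)a\big)_+^p\le C_\delta\big(a^p-b^p-pb^{p-1}(a-b)\big)\qquad(a,b\ge0).
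\]
Take $a=h$ and $b=E_\ell h$, and integrate. The last term has integral zero, so
$\|e_\ell(h)\|_p^p\le C_\delta(\|h\|_p^p-\|E_\ell h\|_p^p)$. By Minkowski's and H\"older's inequalities,
\[
 \|G_j(h)\|_p^p\le C_\delta Q^pm^{p-1}\sum_{\ell\in\cP}\frac1\ell\big(\|h\|_p^p-\|E_\ell h\|_p^p\big).
\]

\emph{Step 3. Conclusion.} By \eqref{eq:excess},
\[
 \sup_jM_{j,j+m}f_j\le Qf^*+\Big(\sum_jG_j(f_j)^p\Big)^{1/p}.
\]
Lemma \ref{lem:model}(ii) gives $\Ebb\sum_j\|G_j(f_j)\|_p^p\le C_\delta Q^pm^{p+1}\|f\|_p^p$.
Together with Lemma \ref{lem:model}(i) and \eqref{eq:GM}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:abstract}: The uniform maximal inequality}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
Let $p_0<p\le2$. Choose $p_0<p_1<p$, and write $1/p=(1-\theta)/p_1+\theta/2$ with
$0<\theta\le1$. The operator $\cG_m$ is a supremum of moduli of linear operators. After
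linearizing the supremum, we may apply the Riesz--Thorin theorem to
Proposition \ref{prop:global} (with exponent $p_1$) and Proposition \ref{prop:L2}. We get
\[
 \|\cG_mf\|_p\le C_\delta m^3\,2^{((1-\theta)\delta-\theta\gamma)m}\|f\|_p .
\]
For $\delta<\theta\gamma$ this is summable in $m$. The theorem follows from \eqref{eq:toS} and
\eqref{eq:decomp}. The range $p>2$ is obtained by interpolation with the trivial bound on $L^\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conv}: Convergence of the means of Riemann sums}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
The operator $R_n$ is the conditional expectation onto the $1/n$-periodic functions, and
$R_aR_b=R_{ab}$ when $a$ and $b$ are coprime. So Theorem \ref{thm:abstract} applies with
$E_\ell=R_\ell$.

Every $n$ is a product $ab$ of coprime integers, where $a$ is squarefree and $b$ is squarefull
(that is, $\ell\mid b$ implies $\ell^2\mid b$). Hence
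\[
 R^*f\le\sum_{b\ \mathrm{squarefull}}\frac1b\ \sup_{N\ge1}\frac1N\sqf_{a\le N}R_a\big(R_b|f|\big),
\]
where the supremum over real $N$ is the same as over integers. The reciprocals of the squarefull
numbers have a finite sum, so $R^*$ is bounded on $L^p(\T)$.

If $g$ is a trigonometric polynomial, then $R_ng=\int g\,d\m$ for large $n$. Therefore
\[
 \limsup_{N\to\infty}\frac1N\sum_{n\le N}\Big|R_nf-\int f\,d\m\Big|\le R^*(f-g)+\|f-g\|_1 .
\]
We may assume $p<\infty$. Then the right side has arbitrarily small $L^p$ norm for a suitable $g$,
so the left side vanishes almost everywhere.
\end{proof}

\section{Obstruction by the homomorphism $n\mapsto\log n$}\label{sec:obstruction}

\subsection{Failure of the maximal inequality at $p_0$}
We construct functions that realize the constant of Lemma \ref{lem:shift} at all primes at once.

\begin{proposition}\label{prop:lower}
The operator $R^*$ is unbounded on $L^{p_0}(\T)$.
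\end{proposition}

\begin{proof}
Write $p=p_0$ and $c=c(p)=1/p'$.

\emph{Step 1. The weights.} For every prime $\ell$ put
$\theta_\ell=\lfloor\ell/p\rfloor/\ell\in(0,1)$ and
\[
 \alpha_\ell(0)=\big(p(1-\theta_\ell)\big)^{-1/p},\qquad\alpha_\ell(1)=(p'\theta_\ell)^{-1/p}.
\]
Then $(1-\theta_\ell)\alpha_\ell(0)^p+\theta_\ell\alpha_\ell(1)^p=1$. As
$\theta_\ell=1/p+O(1/\ell)$,
\[
 c_\ell:=(1-\theta_\ell)\alpha_\ell(0)\cdot\theta_\ell\alpha_\ell(1)^{p-1}
 =\kappa(p)\,\theta_\ell^{1/p}(1-\theta_\ell)^{1/p'}=c+O(1/\ell).
\]
For squarefree $n$ let $c_n=\prod_{\ell\mid n}c_\ell$. We claim that
\begin{equation}\label{eq:sum}
 \sqf_{\log n\le u}\frac{c_n}n\ge C^{-1}u^c\qquad(u\ge1).
\end{equation}
Indeed, for $v\ge1$, give weight $c_n/n$ to each squarefree $n$ composed of primes with
$\log\ell\le v$. The total weight is $\prod(1+c_\ell/\ell)\asymp v^c$, by \eqref{eq:mertens}. By
\eqref{eq:primes}, the mean of $\log n$ is at most $C_1v$ for some constant $C_1$. So half of the
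weight lies on $\log n\le2C_1v$. This proves \eqref{eq:sum} for large $u$, and the term $n=1$ takes
care of bounded $u$.

\emph{Step 2. The test functions.} Let $K\ge2$ and $L=\prod_{\log\ell\le K}\ell$. For
$\ell\mid L$ define $\xi_\ell:\T\to\{0,1\}$ by declaring $\xi_\ell(x)=1$ if the residue of
$\lfloor Lx\rfloor$ modulo $\ell$ is one of $1,\dots,\lfloor\ell/p\rfloor$. By the Chinese remainder
theorem, the $\xi_\ell$ are independent, with means $\theta_\ell$. For $n\mid L$, the operator $R_n$
acts on functions of the $\xi_\ell$ by integrating out those with $\ell\mid n$. Put
\[
 \alpha:=\prod_{\ell\mid L}\alpha_\ell(\xi_\ell),\qquad
 \Theta:=\sum_{\ell\mid L}\xi_\ell\log\ell,\qquad
 \beta(u):=(1+u)^{-1/p'}\one_{[0,K+1]}(u),
\]
and, for $k\in\Z$,
\[
 h_k:=\alpha\,\one_{\{k\le\Theta<k+1\}},\qquad g_k:=\alpha^{p-1}\beta(\Theta-k).
\]
Since $\int\alpha^p\,d\m=1$,
\begin{equation}\label{eq:norms}
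 \sum_k\|h_k\|_p^p=1,\qquad\sum_k\|g_k\|_{p'}^{p'}\le C\log K .
\end{equation}

\emph{Step 3. The lower bound.} A squarefree $n\le e^K$ divides $L$. Put
$\xi_n=\prod_{\ell\mid n}\xi_\ell$ and $\bar\xi_n=\prod_{\ell\mid n}(1-\xi_\ell)$. Changing $\xi_\ell$
from $0$ to $1$ for all $\ell\mid n$ increases $\Theta$ by exactly $\log n$. So
$\xi_nR_n(\bar\xi_nh_k)$ vanishes at $x$ unless
\begin{equation}\label{eq:window}
 \log n\le\Theta(x)-k<\log n+1 .
\end{equation}
For fixed $x$ and $k$, the integers satisfying \eqref{eq:window} lie in $(e^{u-1},e^u]$, where
$u=\Theta(x)-k$. It follows that
\[
 \sqf_{n\le e^K}\frac1n\,\xi_nR_n(\bar\xi_nh_k)\le e\,R^*h_k .
\]
Under \eqref{eq:window} we also have $g_k\ge\alpha^{p-1}(2+\log n)^{-c}$. Multiply by $g_k$, integrate,
and sum over $k$, using $\sum_kh_k=\alpha$. This gives
\[
 e\sum_k\int g_k\,R^*h_k\,d\m\ge\sqf_{n\le e^K}\frac{(2+\log n)^{-c}}n
 \int\alpha^{p-1}\xi_n\,R_n(\bar\xi_n\alpha)\,d\m .
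\]
By independence, the last integral equals $c_n$. By \eqref{eq:sum} and partial summation, the right
side is therefore at least
\[
 C^{-1}\int_1^K\frac{u^c}{(2+u)^{1+c}}\,du\ge C^{-1}\log K .
\]
If $R^*$ were bounded on $L^p(\T)$, H\"older's inequality and \eqref{eq:norms} would bound the left
side by $C(\log K)^{1/p'}$. This is impossible for large $K$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:div}: Divergence below the critical exponent}

\begin{proof}[Proof of Theorem \ref{thm:div}]
The first assertion is Proposition \ref{prop:lower}. Choose exponents $1<q_j\uparrow p_0$ with
$q_j<p_0$. The operator $R^*$ is bounded on $L^\infty$. By the Marcinkiewicz interpolation theorem and
Proposition \ref{prop:lower}, it is not of weak type $(q_j,q_j)$. Hence, for any $\varepsilon_j>0$, there
is $h_j\ge0$ with
\[
 b_j:=\m\{R^*h_j>1\}>0,\qquad\|h_j\|_{q_j}^{q_j}\le\varepsilon_jb_j .
\]
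By monotone convergence we may take $h_j$ bounded.

On average, $\lceil j/b_j\rceil$ independent uniform translates of $\{R^*h_j>1\}$ leave uncovered a set
of measure at most $e^{-j}$. Fix translations which do at least this well, and let $g_j$ be the maximum
of the corresponding translates of $h_j$. Since $R^*$ commutes with translations,
\[
 \m\{R^*g_j>1\}\ge1-e^{-j},\qquad\|g_j\|_{q_j}^{q_j}\le(j+1)\varepsilon_j .
\]
Choose $\varepsilon_j$ so that $\|g_j\|_{q_j}\le4^{-j}$, and put $f=\sum_j2^jg_j$. Each $g_j$ is bounded,
so $f\in L^p(\T)$ for every $p<p_0$. By the Borel--Cantelli lemma, $R^*f=\infty$ almost everywhere. Each
individual mean \eqref{eq:means} is finite almost everywhere, so the upper limit of the means is
infinite almost everywhere.
\end{proof}

\subsection{Proof of Corollary \ref{cor:farey}: Averages over Farey fractions}

\begin{proof}[Proof of Corollary \ref{cor:farey}]
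For $f\ge0$, let $F^*f$ be the supremum over $N$ of the Farey averages. Recall that
$\#\cF_N\asymp N^2$. Since $\sum_{r\in\cF_N}f(x+r)\le\sum_{n\le N}nR_nf(x)$, we have $F^*f\le CR^*f$.
The sets $\cF_N$ are equidistributed, so the averages converge for trigonometric polynomials. The first
assertion follows as in the proof of Theorem \ref{thm:conv}.

Conversely, a fraction with reduced denominator $d\le N$ occurs in $\sum_{n\le N}R_nf$ with total weight
at most $(1+\log(N/d))/d$. Grouping the denominators dyadically, we find
\[
 \sum_{n\le N}R_nf\le C\sum_{2^k\le N}2^k\big(1+\log(N/2^k)\big)F^*f\le CN\,F^*f .
\]
So $R^*f\le CF^*f$, and the second assertion follows from Theorem \ref{thm:div}.
\end{proof}

\end{document}
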